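\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\KK}{\mathrm{K3}^{[n]}}
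\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}

\title[Parshin's Conjecture for Fano Varieties of K3 Type]{Isogenies, Elliptic Surfaces and Parshin's Conjecture for Fano Varieties of K3 Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Parshin's conjecture for cubic fourfolds, Gushel--Mukai fourfolds and hyperplane sections of $\Gr(3,10)$: over any finite field, their higher $K$-groups are torsion. This follows from a polynomial equation for Frobenius which holds modulo rational equivalence. No associated K3 surface and no Kuga--Satake cycle is assumed to exist. We deduce the Bloch--Beilinson conjecture on homologically trivial cycles for the base changes of these varieties to global function fields. The geometric input is that every projective hyperk\"ahler manifold of $\KK$-type is isogenous to one containing a non-isotropic family of elliptic curves. The arithmetic input is a Chern class computation on Drinfeld modular surfaces.
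\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the Frobenius endomorphism of a motive of K3 type, taken modulo rational equivalence. The isogeny theory of Huybrechts \cite{Huy}, Yang \cite{Yang} and Bragg--Yang \cite{BY} seeks to handle such motives in the way one handles abelian varieties, and it describes how isogenies act on cohomology. For an abelian variety over a finite field one knows more: the Weil polynomial annihilates Frobenius itself, and not merely its action on cohomology. This fact is what gives access to algebraic cycles and $K$-theory. We prove a statement of this kind for the motive of a cubic fourfold and for two related families.

Let $\bF_q$ be a finite field of arbitrary characteristic $p$. All motives are Chow motives with rational coefficients, and $\Phi$ denotes the Frobenius endomorphism of a motive over $\bF_q$.

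\begin{definition}\label{def:Weil}
A motive $N$ over $\bF_q$ is \textbf{Weil of weight $w$} if $P(\Phi)=0$ in $\End(N)$ for some nonzero $P\in\bQ[T]$ whose complex roots all have absolute value $q^{w/2}$.
\end{definition}

We consider the following smooth projective varieties $Y$, of dimension $2m$:
\begin{enumerate}[label=\upshape{(\alph*)}]
\item cubic fourfolds in $\bP^5$;
\item Gushel--Mukai fourfolds, that is, intersections of the cone in $\bP^{10}$ over $\Gr(2,5)$ with two hyperplanes and a quadric;
\item Pl\"ucker hyperplane sections of $\Gr(3,10)$.
\end{enumerate}
In each case the motive $\fh(Y)$ is the sum of powers of the Lefschetz motive $\bL$ and a \textbf{vanishing motive} $\fv(Y)$ (see \S\ref{ssec:generic}). In characteristic zero $\fv(Y)$ has Hodge numbers $(1,20,1)$. Its transcendental part can have rank $22$, and then it does not come from any K3 surface. Our first theorem is the following.

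\begin{theorem}\label{thm:Weil}
Let $Y$ be a variety of type \textup{(a)}, \textup{(b)} or \textup{(c)} over $\bF_q$. Then $\fv(Y)$ is Weil of weight $2m$.
\end{theorem}

Parshin's conjecture asserts that $K_i(X)$ is torsion for $i>0$ whenever $X$ is smooth and projective over a finite field. A conjecture of Beilinson asserts that rational and numerical equivalence agree on such an $X$, with rational coefficients.

\begin{theorem}\label{thm:Parshin}
Let $Y$ be as in Thm~\ref{thm:Weil}. Then $K_i(Y)$ is torsion for all $i>0$. Moreover, for every smooth projective curve $C$ over $\bF_q$, the conjectures of Parshin and Beilinson hold for $Y\times C$.
\end{theorem}

Parshin's conjecture is due to Quillen for points \cite{Qui} and to Harder for curves \cite{Har}. Soul\'e \cite{Sou} introduced the use of Frobenius weights on Chow motives, which we follow. Geisser \cite{Gei} derived Parshin's conjecture from those of Tate and Beilinson, and Kahn \cite{Kahn} proved it for varieties of abelian type which satisfy the Tate conjecture. The Tate conjecture for abelian varieties over finite fields is the subject of the recent preprint \cite{OAI1}. For cubic fourfolds the Tate conjecture is known in odd characteristic \cite{MP}, but the motive is known to be of abelian type only in special families (see e.g.\ \cite{Lat,Bul}). The algebraicity of the Kuga--Satake correspondence is open even for K3 surfaces; the preprint \cite{OAI2} has been withdrawn.

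We replace the Kuga--Satake abelian variety by an elliptic surface, for which the required correspondence can be constructed.

\begin{theorem}\label{thm:elliptic}
Let $Y$ be a variety of type \textup{(a)}, \textup{(b)} or \textup{(c)} over any algebraically closed field. There is a finite disjoint union $S$ of elliptic surfaces such that $\fv(Y)$ is a direct summand of $\fh(S)\otimes\bL^{m-1}$.
\end{theorem}

For a complex K3 surface the corresponding statement is classical, because the surface is swept out by elliptic curves \cite{MM}. We derive Thm~\ref{thm:elliptic} from a hyperk\"ahler version of this fact. Call two projective hyperk\"ahler manifolds \textbf{isogenous} if there is a Hodge isometry between their second rational cohomology groups.

\begin{theorem}\label{thm:HK}
Every complex projective hyperk\"ahler manifold $X$ of $\KK$-type is isogenous to a projective $X'$ of the same type which receives a morphism from an elliptic surface $S$ along which the symplectic form has nonzero pullback. Consequently, there is an algebraic correspondence $\HH^2(X,\bQ)\to\HH^2(S,\bQ)$ which is nonzero on $\HH^{2,0}(X)$.
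\end{theorem}

Elliptic curves of minimal degree on the variety of lines of a cubic fourfold were studied by Nesterov and Oberdieck \cite{NO}. The curves used here are constructed differently.

\begin{remark}
We do not prove that $\fv(Y)$ is finite dimensional in the sense of Kimura, nor that the polynomial in Thm~\ref{thm:Weil} can be taken to be the characteristic polynomial. As a result, we do not obtain Parshin's conjecture for $Y\times Y$ or for the hyperk\"ahler varieties attached to $Y$.
\end{remark}

\subsection{Applications to cycles over global function fields}
The conjectures of Bloch and Beilinson predict that, over a global field, homologically trivial cycles on a variety without odd cohomology are torsion. We confirm this for the constant families of the varieties above.

\begin{corollary}\label{cor:global}
Let $Y$ be as in Thm~\ref{thm:Weil} and let $K$ be a global function field with constant field $\bF_q$. Then $\CH^*(Y)_\bQ\to\CH^*(Y_K)_\bQ$ is an isomorphism, every homologically trivial cycle on $Y_K$ is torsion, and $K_i(Y_K)$ is torsion for $i\ge2$.
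\end{corollary}

For example, if $Y$ is a cubic fourfold over $\bF_q$, then any two lines on $Y$ defined over the algebraic closure of $\bF_q(t)$ are rationally equivalent up to torsion.

\subsection{Ideas of proof}
(1) For Thm~\ref{thm:HK}, take an immersed elliptic curve $\Gamma$ on a K3 surface $T$ and a point of order $n$ on $\Gamma$. The orbits of translation by this point form an elliptic curve in $T^{[n]}$. Its normal bundle has only one section, because the other directions are twisted by nontrivial torsion line bundles. The curve therefore survives in all nearby deformations which preserve its class. This gives an open set of periods, and every Hecke orbit meets that set. Markman's theorem on isogenies \cite{Mar} supplies the correspondence. Bragg and Yang combine isogenies with the density of Hecke orbits in a similar way in their work on good reduction \cite[\S8]{BY}.

(2) Thm~\ref{thm:elliptic} holds modulo homological equivalence for the generic $Y$, by (1). The generic vanishing motive has only scalar endomorphisms, so it then holds modulo rational equivalence. This is an instance of Voisin's method of spreading cycles \cite{Voi} (see also \cite{FLV}). We then specialize, using that every component of a degeneration of an elliptic surface is dominated by an elliptic surface.

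(3) It remains to find an equation for Frobenius on an elliptic surface. By Drinfeld's modularity theorem, we may work on a moduli surface of Drinfeld modules. The modules which receive a map of degree $d$ from a given one form a zero-cycle, which is a sum of Frobenius translates of Hecke translates. We express this cycle through the zero loci of sections of vector bundles. For large $d$ its class depends only on the characteristic of the given module. It follows that the $L$-function of the elliptic curve annihilates Frobenius. This is a version for cycles of the Godement--Jacquet method. Its closest antecedents are Anderson's two-dimensional Stickelberger theorem in rank one \cite{And92} and the special cycles on moduli of shtukas of Feng--Yun--Zhang \cite{FYZ} and Feng--Khan \cite{FK}. Kondo and Yasuda \cite{KY} used Drinfeld modular curves to study $K_1$ and $K_2$ of elliptic curves modulo divisible subgroups.

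\subsection{Plan of paper}
In \S\ref{sec:Weil} we give a criterion, in terms of zero-cycles, for the motive of a surface to be Weil. In \S\ref{sec:Drinfeld} we verify it for elliptic surfaces. Thm~\ref{thm:HK} is proved in \S\ref{sec:HK}, and Thm~\ref{thm:elliptic} in \S\ref{sec:spread}. The remaining statements are deduced in \S\ref{sec:proofs}.

\subsection{Notation}
\begin{itemize}
\item From now on, Chow groups have rational coefficients. The functor $\fh$ is contravariant.
\item $\HH^j(N,n)$ is the rational motivic cohomology of a motive $N$. Thus $\HH^j(\fh(X),n)=\CH^n(X,2n-j)$ and $K_i(X)_\bQ=\bigoplus_n\HH^{2n-i}(\fh(X),n)$ by \cite{Blo}.
\item An \emph{elliptic surface} is a smooth projective geometrically connected surface with a morphism to a curve whose generic fiber is an elliptic curve. It has a section, and it need not be minimal.
\item $\Omega$ is an algebraically closed field of infinite transcendence degree over $\bF_q$. For a variety $S$ over $\bF_q$, we write $F$ for the Frobenius morphism of $S$ and for its base change to $\Omega$.
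\end{itemize}

\section{Weil motives and zero-cycles}\label{sec:Weil}

\subsection{Weights}
The endomorphism $\Phi$ commutes with all morphisms of motives over $\bF_q$ and is compatible with tensor products. It acts on $\HH^j(N,n)$ as multiplication by $q^n$ (see \cite{Sou,Gei}). The next lemma follows at once.

\begin{lemma}\label{lem:weights}
Direct sums and summands of Weil motives of weight $w$ are Weil of weight $w$, and weights add under tensor products. There are no nonzero morphisms between Weil motives of different weights. If $N$ is Weil of weight $w$, then $\HH^j(N,n)=0$ unless $w=2n$.
\end{lemma}

Rational Chow groups and $K$-groups inject under finite extensions of the ground field. Hence being Weil, and the conjectures of Parshin and Beilinson, can be checked after such an extension. We will do this without further comment.

For a smooth projective geometrically connected surface $S$, we use the decomposition of \cite[\S7.2]{KMP}. After a finite extension it reads
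\[
\fh(S)=\mathbf{1}\oplus\fh^1(S)\oplus\fh^2(S)\oplus\fh^3(S)\oplus\bL^2,\qquad \fh^2(S)=\bL^{\oplus\rho}\oplus\ft(S).
\]
Here $\fh^1(S)$ is a summand of the $\fh^1$ of a curve and $\fh^3(S)\cong\fh^1(S)\otimes\bL$. By Weil's theorem, $\fh^i(S)$ is Weil of weight $i$ for $i\ne2$. For these $i$, a summand of $\fh^i(S)$ with zero $\ell$-adic cohomology is zero, because summands of the $\fh^1$ of curves correspond to abelian varieties up to isogeny.

\subsection{Generic zero-cycles}
Let $S$ be a smooth surface over $\bF_q$, not necessarily proper or connected. Call a point of $S(\Omega)$ \emph{generic} if it lies over a generic point of $S$. Let $\cA(S)$ be the quotient of $\CH_0(S_\Omega)$ by the classes of the non-generic points. Equivalently,
\[
\cA(S)=\varinjlim_U\CH_0(U_\Omega),
\]
where $U$ runs over the dense open subsets of $S$ defined over $\bF_q$.

A morphism $h\colon S'\to S$ of such surfaces is finite over a dense open subset of $S$. It therefore induces $h_*\colon\cA(S')\to\cA(S)$, $[z]\mapsto[h(z)]$. This map commutes with $F_*$, and it is surjective if $h$ is dominant. The map $F_*$ is bijective, since $F$ is a finite universal homeomorphism.

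\begin{lemma}\label{lem:criterion}
Let $S$ be smooth, projective and geometrically connected. Suppose that $P(F_*)=0$ on $\cA(S)$, where $P\in\bQ[T]$ is nonzero and its roots have absolute value at most $q$. Then $\ft(S)$ is Weil of weight $2$.
\end{lemma}

\begin{proof}
Let $Z\in\CH^2(S\times S)$ be obtained by evaluating $P$ on the graph of $F$. An embedding $\bF_q(S)\subset\Omega$ gives a point $\eta\in S(\Omega)$, and the fiber of $Z$ over $\eta$ is $P(F_*)[\eta]$. This class vanishes in $\CH_0(U_\Omega)$ for some $U$, and hence in $\CH_0(U_{\bF_q(S)})$. So $Z$ vanishes on $U'\times U$ for some dense open $U'$. It is thus represented by a cycle each of whose components fails to dominate one of the two factors. Such a cycle induces the zero endomorphism of $\ft(S)$ by \cite[Thm~7.4.3]{KMP}. The same holds for the transpose of $Z$. As $F$ has degree $q^2$, we obtain
\[
P(\Phi)=0=P(q^2\Phi^{-1})\quad\text{in }\End(\ft(S)).
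\]
Every root $\alpha$ of the minimal polynomial of $\Phi$ therefore satisfies $|\alpha|\le q$ and $|q^2/\alpha|\le q$.
\end{proof}

\section{Frobenius on Drinfeld modular surfaces}\label{sec:Drinfeld}

This section supplies the arithmetic input.

\begin{theorem}\label{thm:surface}
If $S$ is an elliptic surface over $\bF_q$, then $\fh^2(S)$ is Weil of weight $2$.
\end{theorem}

\subsection{Drinfeld modules and their sheaves}
Let $C$ be a smooth projective geometrically connected curve over $\bF_q$, let $\infty\in C(\bF_q)$, and set $A=\HH^0(C\smallsetminus\infty,\cO)$. Fix a nonzero proper ideal $\fn\subset A$. Let $M$ be the moduli scheme of Drinfeld $A$-modules of rank $2$ with full level $\fn$ structure and characteristic prime to $\fn$. It is affine and smooth of relative dimension $1$ over $\Spec A\smallsetminus V(\fn)$ (see \cite{Dr74} and \cite[Ch.~1]{Lau}). We view $M$ as a smooth surface over $\bF_q$.

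For an $\bF_q$-algebra $R$, let $R\{\tau\}$ be the skew polynomial ring with $\tau r=r^q\tau$, and let $\partial\colon R\{\tau\}\to R$ be the constant term. Locally on $\Spec R$, a Drinfeld module is a homomorphism $\varphi\colon A\to R\{\tau\}$ such that, for $a\neq0$, the polynomial $\varphi_a$ has degree $2\deg a$ and invertible leading coefficient. Its characteristic is $\partial\circ\varphi$. The map $F$ on $M(\Omega)$ raises all coefficients to the $q$-th power.

Let $\bM(\varphi)$ be $R\{\tau\}$ with the $A\otimes R$-module structure $(a\otimes r)\cdot f=rf\varphi_a$. Write $\sigma$ for the product of the identity of $C$ with the absolute $q$-Frobenius of the base. Left multiplication by $\tau$ defines a linear map $t_\varphi\colon\sigma^*\bM(\varphi)\to\bM(\varphi)$, whose cokernel is $R$ with $A$ acting through the characteristic. We use the following standard facts \cite{Dr77,And86,BS}, which globalize over any base.

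\begin{enumerate}[label=\upshape{(\roman*)}]
\item $\bM(\varphi)$ extends to an increasing chain of rank $2$ bundles $\cF_i$ on $C\times\Spec R$. We have $\cF_{i+2}=\cF_i(\infty)$, each $\cF_i/\cF_{i-1}$ is a line bundle on $\infty\times\Spec R$, and $\HH^0(\cF_i)$ consists of the skew polynomials of degree at most $i$.
\item $t_\varphi$ extends to maps $\sigma^*\cF_i\to\cF_{i+1}$, which are isomorphisms near $\infty$.
\item A level structure amounts to a trivialization of $\bM(\varphi)/\fn\bM(\varphi)$ in which $t_\varphi$ is the identity. This identification is functorial, by the duality between $\bM(\varphi)/\fn\bM(\varphi)$ and the $\fn$-torsion of $\varphi$.
\end{enumerate}

Given two modules equipped with chains $\cF_\bullet$ and $\cG_\bullet$, we say that a linear map between them has \emph{degree at most $d$} if it sends $\cF_i$ into $\cG_{i+d}$ for all $i$.

\subsection{The relation}
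Let $z\in M(\Omega)$ correspond to a module $\varphi$ whose characteristic $x\colon A\to\Omega$ is injective. For $e,d\ge0$ define zero-cycles on $M_\Omega$ by
\[
T_e(z)=\sum_G[\varphi/G],\qquad Z_d(z)=\sum_{n=0}^dF^n_*\,T_{d-n}(z).
\]
Here $G$ runs over the finite $A$-submodules of $\varphi$ of order $q^e$ which meet the $\fn$-torsion trivially, and $\varphi/G$ has the induced level structure.

\begin{proposition}\label{prop:relation}
If $z,z'\in M(\Omega)$ have the same injective characteristic, then $Z_d(z)=Z_d(z')$ in $\CH_0(M_\Omega)$ for all large $d$.
\end{proposition}

\begin{proof}
Let $\psi$ be the universal module over $M_\Omega$, with chain $\cF_\bullet$. Let $\cG_\bullet$ be the chain of $\varphi$ on $C_\Omega$. We pull $\varphi$ and $\cG_\bullet$ back to $M_\Omega$ without changing notation, and write $\pi\colon C\times M_\Omega\to M_\Omega$ for the projection.

\emph{Step 1: vector bundles.}
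Let $V^1$ be the sheaf on $M_\Omega$ of linear maps $\bM(\psi)\to\bM(\varphi)$ of degree at most $d$ whose reduction modulo $\fn$ is an $\cO_{M_\Omega}$-multiple of the identity matrix. Let $V^0\subset V^1$ consist of the maps whose reduction is zero. Define $W^0\subset W^1$ in the same way, using maps $\sigma^*\bM(\psi)\to\bM(\varphi)$ of degree at most $d+1$. We have $V^0=\pi_*\cH_d$, where $\cH_d$ is the kernel of the surjection
\begin{equation}\label{eq:H}
\cF_0^\vee\otimes\cG_d(-\fn)\longrightarrow\mathcal{H}om(\cF_{-1}/\cF_{-2},\,\cG_d/\cG_{d-1}).
\end{equation}
Since $\cH_{d+2}=\cH_d(\infty)$ and $M$ is quasi-compact, $R^1\pi_*\cH_d=0$ for large $d$. Then $V^0$ is a vector bundle whose formation commutes with base change, and $V^1$ is an extension of $\cO$ by $V^0$. The same applies to $W^0$ and $W^1$. Because $\deg\cG_{d+1}=\deg\cG_d+1$, Riemann--Roch gives $\rk W^i=\rk V^i+2$.

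By \eqref{eq:H}, the classes of these four bundles in $K_0(M_\Omega)_\bQ$ depend on $z$ only through the classes of the $\cG_i$ in $K_0(C_\Omega)_\bQ$. These are determined by $\det\cG_0\in\Pic(C_\Omega)_\bQ$. By (ii),
\[
\sigma^*\det\cG_0\cong(\det\cG_0)(\infty-x).
\]
So the determinants attached to $z$ and $z'$, which have the same degree by (i), differ by an element of the finite group $\Pic^0(C)(\bF_q)$. Hence the ranks and rational Chern classes of $V^i$ and $W^i$ are the same for $z$ and $z'$.

\emph{Step 2: a zero locus.}
Fix $i\in\{0,1\}$ and write $V=V^i$ and $W=W^i$. Consider
\[
\alpha\colon V\to W,\quad g\mapsto g\circ t_\psi,\qquad\qquad
\beta\colon\sigma^*V\to W,\quad \sigma^*g\mapsto t_\varphi\circ\sigma^*g.
\]
Both maps are injective on every fiber, because $t_\psi$ and $t_\varphi$ are generically isomorphisms. Let $\bP(V)$ be the bundle of lines in $V$. On it, $\alpha$ embeds $\cO(-1)$ as a subbundle of $W$, and $\beta$ defines a section of
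\[
Q=\bigl(W/\alpha(\cO(-1))\bigr)\otimes\cO(q).
\]
Let $D^i$ be the zero scheme of this section. Note that $\rk Q=\rk V+1=\dim\bP(V)$.

On $D^i$, a local generator $g$ of $\cO(-1)$ satisfies $\beta(\sigma^*g)=c\,\alpha(g)$ for a unit $c$. \'Etale locally we can rescale $g$ so that $c=1$, and $g$ is then unique up to $\bF_q^\times$. The equation now says that $g$ commutes with left multiplication by $\tau$. Equivalently, $g$ is right multiplication by a skew polynomial $f$ with
\begin{equation}\label{eq:f}
\deg f\le d,\qquad \psi_af=f\varphi_a\quad(a\in A).
\end{equation}

At an $\Omega$-point write $f=\tau^nf_0$ with $\partial f_0\ne0$. Then $G=\ker f_0$ is a finite $A$-submodule of $\varphi$, the module $\psi$ is the $n$-th Frobenius twist of $\varphi/G$, and $\deg f=n+\dim_{\bF_q}G$. In particular $D^i$ is finite. At a point of $D^1\smallsetminus D^0$, the reduction of $g$ modulo $\fn$ is a scalar in $\bF_q^\times$, which we normalize to be $1$. By (iii), this means that $f$ carries the level structure of $\varphi$ to that of $\psi$. Thus the points of $D^1\smallsetminus D^0$ correspond bijectively to the terms of $Z_0(z)+\dots+Z_d(z)$.

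\emph{Step 3: $D^i$ is reduced.}
A tangent vector at a point $(\psi,f)$ gives a solution $(\psi+\varepsilon\psi',f+\varepsilon f')$ of \eqref{eq:f} over $\Omega[\varepsilon]/(\varepsilon^2)$, with $\deg\psi'_a\le\deg\psi_a$. Since $\tau\varepsilon=0$, the equation becomes
\begin{equation}\label{eq:tangent}
f'\varphi_a-x(a)^{q^n}f'=\psi'_af.
\end{equation}
Fix a nonconstant $a$, so that $x(a)$ is transcendental over $\bF_q$. Consider right multiplication by $\varphi_a$ on the finite dimensional space $\Omega\{\tau\}/\Omega\{\tau\}f$. On the quotient $\Omega\{\tau\}/\Omega\{\tau\}f_0=\operatorname{Hom}_{\bF_q}(G,\Omega)$, its eigenvalues are algebraic over $\bF_q$. On the subspace with basis $f_0,\tau f_0,\dots,\tau^{n-1}f_0$, they are $x(a)^{q^j}$ for $0\le j<n$. So $x(a)^{q^n}$ is not an eigenvalue, and \eqref{eq:tangent} forces $f'=uf$ for some $u\in\Omega\{\tau\}$.

Substituting, we find $\psi'_a=u\psi_a-\partial(\psi_a)u$ for all $a$. The degree bound on $\psi'_a$ shows that $u\in\Omega$. The deformation is then obtained from the trivial one by the change of coordinate $1+\varepsilon u$. Level structures deform uniquely, so the tangent vector is zero.

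\emph{Step 4: conclusion.}
By Steps 2 and 3, the sum of the points of $D^i$ represents the top Chern class of $Q$. Its pushforward to $M_\Omega$ is a polynomial in the Chern classes of $V^i$ and $W^i$ which depends only on their ranks and on $q$. Subtracting the case $i=0$ from the case $i=1$ and using Step 1, we get
\[
Z_0(z)+\dots+Z_d(z)=Z_0(z')+\dots+Z_d(z')
\]
for all large $d$. Now take the difference of two consecutive identities.
\end{proof}

\subsection{Elliptic surfaces}
Set $K=\bF_q(C)$ and let $J$ be the Jacobian of the smooth compactification of $M_K$. For a place $v\nmid\fn\infty$, let $T_v$ be the Hecke correspondence which sums over the quotients by submodules isomorphic to $A/v$, and let $S_v$ be the quotient by the $v$-torsion. The usual count of sublattices gives
\begin{equation}\label{eq:Euler}
\sum_{e\ge0}T_eu^e=\prod_{v\nmid\fn\infty}\bigl(1-T_vu^{\deg v}+q^{\deg v}S_vu^{2\deg v}\bigr)^{-1}.
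\end{equation}
We need the modularity theorem, which combines results of Deligne, Drinfeld and Zarhin.

\begin{theorem}[{\cite{Dr74}, \cite[\S8]{GR}}]\label{thm:modular}
Let $E/K$ be an elliptic curve with split multiplicative reduction at $\infty$ and conductor dividing $\fn\infty$. There is a surjective homomorphism $J\to E$ over $K$ under which, for all $v\nmid\fn\infty$, the operator $S_v$ corresponds to the identity and $T_v$ corresponds to multiplication by the trace of Frobenius $a_v(E)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
Let $E/K$ be the generic fiber of $S\to C$. We verify the hypothesis of Lem.~\ref{lem:criterion}. It suffices to do so after enlarging $\bF_q$ and replacing $S$ by a surface which dominates it. We may therefore assume either that $S=C\times E_0$ and $C$ has a rational point, or that $E$ has split multiplicative reduction at a rational point $\infty$.

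In the first case $\cA(S)$ is a quotient of $\Pic^0(C_\Omega)\otimes E_0(\Omega)\otimes\bQ$, compatibly with Frobenius. The hypothesis then follows from Weil's theorem.

In the second case choose $\fn$ as in Thm~\ref{thm:modular}. There is a $K$-morphism $M_K\to J$ which induces multiplication by a positive integer on divisors of degree zero on each geometric component. Composing with $J\to E$ and spreading out, we get a morphism $h$ from a dense open subset of $M$ to $S$, defined over $\bF_q$.

Let $x\in C(\Omega)$ lie over the generic point. The zero section of $S$ consists of non-generic points, so $y\mapsto[y]$ is a homomorphism $E_x(\Omega)\to\cA(S)$. As $x$ varies, the images span $\cA(S)$. Given $y\in E_x(\Omega)$, choose a divisor $D$ on the fiber $M_x$, of degree zero on each component, such that $h_*D$ has sum $y$. Then $h_*D=[y]$ in $\cA(S)$. By \eqref{eq:Euler} and Thm~\ref{thm:modular}, we have $h_*T_e(D)=c_e[y]$, where $\sum c_eu^e$ is the $L$-function of $E$ with the Euler factors at $\fn\infty$ removed.

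Since $E$ is not isotrivial, its full $L$-function is a polynomial whose reciprocal roots have absolute value $q$ \cite{Del}. Removing Euler factors introduces further reciprocal roots of absolute value at most $q^{1/2}$. So $\sum c_eu^e$ is a polynomial, say of degree $b$, and the roots of $P(T)=\sum_ec_eT^{b-e}$ have absolute value at most $q$. For large $d$, Prop.~\ref{prop:relation} gives $Z_d(D)=0$, and therefore
\[
0=h_*Z_d(D)=\sum_{n=0}^dc_{d-n}F_*^n[y]=F_*^{\,d-b}P(F_*)[y].
\]
As $F_*$ is bijective, $P(F_*)=0$ on $\cA(S)$.
\end{proof}

\section{Isogenies and elliptic curves on hyperk\"ahler manifolds}\label{sec:HK}

In this section we work over $\bC$ and prove Thm~\ref{thm:HK}.

\subsection{Deforming curves of genus one}
We use the following standard dimension count twice (compare \cite{BHT}).

\begin{lemma}\label{lem:deform}
Let $X_0$ be a K3 surface or a hyperk\"ahler manifold. Let $f\colon\Gamma\to X_0$ be an unramified map from a connected nodal curve of arithmetic genus one, whose normal bundle $N$ satisfies $h^0(N)=h^1(N)=1$. Let $H\subset\Def(X_0)$ be the smooth hypersurface along which $f_*[\Gamma]$ remains a Hodge class. Then every member of $H$ close to $X_0$ carries a one-dimensional family of small deformations of $f$.
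\end{lemma}

\begin{proof}
The deformation space of the pair $(X_0,f)$ has dimension at least
\[
\dim\Def(X_0)+\chi(N)=\dim H+1.
\]
It maps to $H$. The fiber over $X_0$ has dimension at most $h^0(N)=1$ at $f$, so the nearby fibers have dimension at most one. Hence the fibers have dimension exactly one and the map to $H$ is open.
\end{proof}

\begin{lemma}\label{lem:K3curve}
Let $d\ge1$ and $n\geq2$. There exist a K3 surface $T$, an elliptic curve $\Gamma$, a cyclic subgroup $G\subset\Gamma$ of order $n$, and an immersion $\gamma\colon\Gamma\to T$ such that $L=\gamma_*[\Gamma]$ has square $2d$ and $\gamma$ is injective on every coset of $G$.
\end{lemma}

\begin{proof}
We start from the configuration of Bryan and Leung \cite{BL}. Let $T_0$ be an elliptic K3 surface with a section $\Sigma$, a smooth fiber $E_0$ and an irreducible nodal fiber. Form a chain
\[
\Gamma_0=E_0\cup\Sigma\cup R_1\cup\dots\cup R_d,
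\]
where each $R_j$ is a copy of the normalization of the nodal fiber, and consecutive copies are glued over the node along different branches. The natural map $\gamma_0\colon\Gamma_0\to T_0$ is unramified with normal bundle $\omega_{\Gamma_0}$. Its class $L=\Sigma+(d+1)E_0$ is primitive of square $2d$.

By Lem.~\ref{lem:deform}, $\gamma_0$ is a limit of unramified maps $\gamma\colon\Gamma\to T$ with $\Pic(T)=\mathbf{Z}L$. Such a $\Gamma$ is irreducible, because $L$ is not a sum of two nonzero effective classes. All nodes of $\Gamma_0$ are separating, so $\Gamma$ is smooth of genus one.

Let $c\colon\Gamma_0\to E_0$ be the contraction of the rational components. Under $c$, the curves $\Gamma$ converge to $E_0$ as elliptic curves. Choose $G$ converging to a cyclic subgroup of order $n$ of $E_0$. If injectivity on cosets failed along a sequence of maps tending to $\gamma_0$, we would find $y,y'\in\Gamma_0$ with $\gamma_0(y)=\gamma_0(y')$ and $c(y)\ne c(y')$. This is impossible: $\gamma_0$ embeds $E_0$, and the image of the rational components meets $E_0$ only at $\Sigma\cap E_0$.
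\end{proof}

\subsection{Proof of Theorem \ref{thm:HK}}
Let $h$ be an ample class on $X$, and let $2d$ be its Beauville--Bogomolov square. Take $T,\Gamma,G,\gamma$ and $L$ as in Lem.~\ref{lem:K3curve}. Let $\varpi\colon\Gamma\to E=\Gamma/G$ be the quotient map. Sending a coset to its image in $T$ defines an immersion
\[
f\colon E\to X_0=T^{[n]}
\]
which avoids the exceptional divisor. Its class is Beauville--Bogomolov dual to $L\in\HH^2(T,\mathbf{Z})\subset\HH^2(X_0,\mathbf{Z})$.

Write $\Theta$ for tangent bundles. We have $f^*\Theta_{X_0}=\varpi_*\gamma^*\Theta_T$. The bundle $\gamma^*\Theta_T$ is an extension of $\cO_\Gamma$ by $\cO_\Gamma$, and $\varpi_*\cO_\Gamma=\bigoplus_{j=0}^{n-1}\lambda^j$ for a line bundle $\lambda$ of exact order $n$. So $f^*\Theta_{X_0}$ is semistable of degree zero, and each $\lambda^j$ occurs twice among its Jordan--H\"older factors. The symplectic form gives an exact sequence for the normal bundle,
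\begin{equation}\label{eq:normal}
0\to N'\to N\to\omega_E\to0,\qquad N'=\Theta_E^\perp/\Theta_E .
\end{equation}
The two trivial factors of $f^*\Theta_{X_0}$ are $\Theta_E$ and $\omega_E$. Hence $N'$ is an iterated extension of nontrivial line bundles of degree zero, and $\HH^*(E,N')=0$. In particular $h^0(N)=h^1(N)=1$.

By Lem.~\ref{lem:deform}, every small deformation $X'$ of $(X_0,L)$ carries a one-dimensional family of deformations of $f$. The vanishing of $\HH^*(N')$ is an open condition. So, by \eqref{eq:normal}, contraction with the symplectic form maps the tangent space of this family isomorphically onto $\HH^0(\omega_E)$. The family is therefore smooth, and the symplectic form is nonzero on its total space. Since $L^2>0$, the manifold $X'$ is projective \cite{Huy99}, and our family is an open piece of an algebraic curve of stable maps. After a finite base change, compactification and resolution, we obtain an elliptic surface $S\to X'$ as required.

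It remains to choose $X'$ isogenous to $X$. By the local Torelli theorem, the periods of the manifolds $X'$ fill an open subset $\mathcal U$ of the period domain of $L^\perp\subset\HH^2(X_0,\bQ)$. By Witt's theorem there is an isometry $\HH^2(X,\bQ)\to\HH^2(X_0,\bQ)$ sending $h$ to $L$. It carries the period of $X$ into this domain. The real orthogonal group of $L^\perp$ acts transitively on the domain, and the rational orthogonal group is dense in it, since both are generated by reflections. So we may adjust the isometry to carry the period of $X$ into $\mathcal U$. This gives a Hodge isometry $\HH^2(X,\bQ)\to\HH^2(X',\bQ)$.

Finally, Markman \cite{Mar} proved that every rational Hodge isometry between the second cohomology groups of projective manifolds of $\KK$-type is induced by an algebraic correspondence. Composing it with pullback to $S$ gives the last assertion. \qed

\section{Spreading and specialization}\label{sec:spread}

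\subsection{The generic member}\label{ssec:generic}
Let $G$ be a Grassmannian with Pl\"ucker class $h$, and let $Y\subset G$ be a smooth complete intersection of dimension $2m$. The three cases of interest are multidegree $(3)$ in $\bP^5$, multidegree $(1,2)$ in $\Gr(2,5)$, and multidegree $(1)$ in $\Gr(3,10)$.

For $i\le m$, the form $(e,e')\mapsto\deg(h^{2m-2i}ee'|_Y)$ on $\CH^i(G)$ is nondegenerate, by the hard Lefschetz theorem for $G$. Choose a basis $(e_{ij})_j$ of $\CH^i(G)$ and let $(e_{ij}^\vee)_j$ be the basis of $h^{2m-2i}\CH^i(G)$ dual to it on $Y$. Then
\[
\pi_Y=\Delta_Y-\sum_{i\le m}\sum_je_{ij}^\vee\times e_{ij}-\sum_{i<m}\sum_je_{ij}\times e_{ij}^\vee
\]
is a symmetric projector which kills the restriction of $\CH^i(G)$ for $i\le m$. We set $\fv(Y)=(Y,\pi_Y)$. Its complement in $\fh(Y)$ is a sum of powers of $\bL$, and its cohomology is the vanishing cohomology in degree $2m$.

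A smooth Gushel--Mukai fourfold does not contain the vertex of the cone, so it maps to $\Gr(2,5)$. The same formula then defines $\fv(Y)$ even when this map is not an embedding. The construction is compatible with smooth families.

Let $B$ be the affine space over $\bQ$ of equations of the given multidegree, let $K_0=\bQ(B)$, and let $Y_0/K_0$ be the generic complete intersection.

\begin{lemma}\label{lem:scalar}
Every endomorphism of $\fv(Y_0)$ defined over $K_0$ is a rational scalar.
\end{lemma}

\begin{proof}
Let $\cY\subset B\times G$ be the universal zero locus. Two distinct points of $G$ impose independent conditions on the equations. So the complement of the diagonal in $\cY\times_B\cY$ is a vector bundle over the complement of the diagonal in $G\times G$. Restricting to the generic fiber, we see that $\CH^{2m}(Y_0\times Y_0)$ is spanned by $\Delta_{Y_0}$ and by products $e\times e'$ of classes from $G$ whose codimensions add up to $2m$. One of $e,e'$ has codimension at most $m$, so $\pi_{Y_0}\circ(e\times e')\circ\pi_{Y_0}=0$.
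\end{proof}

\begin{proposition}\label{prop:generic}
In each of the three cases, Thm~\ref{thm:elliptic} holds for $Y_0$ over $\overline{K}_0$.
\end{proposition}

\begin{proof}
Embed $\overline K_0$ in $\bC$ and let $Y$ be the resulting complex variety, which is a very general member of its family. There are a projective manifold $X$ of $\mathrm{K3}^{[2]}$-type and an algebraic correspondence which maps $\HH^{m+1,m-1}(\fv(Y))$ onto $\HH^{2,0}(X)$. In case (a), $X$ is the variety of lines \cite{BD}. In case (b), $X$ is a double EPW sextic, over which the variety of conics on $Y$ is generically a $\bP^1$-bundle \cite{IM}. In case (c), $X$ is the Debarre--Voisin fourfold \cite{DV}.

By Thm~\ref{thm:HK}, we obtain an elliptic surface $S$ and a morphism
\[
u\colon\fv(Y)\to\ft(S)\otimes\bL^{m-1}\subset\fh(S)\otimes\bL^{m-1}
\]
which is nonzero on cohomology. Up to sign, the cup product polarizes both the vanishing cohomology of $Y$ and the transcendental cohomology of $S$, and the transpose ${}^tu$ is the adjoint of $u$. By the Hodge--Riemann relations, ${}^tu\circ u$ has nonzero trace.

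This trace is an intersection number. Hence, after spreading out and specializing, we may assume that $S$ and $u$ are defined over a finite Galois extension $K_1$ of $K_0$. The endomorphism
\[
\sum_{g\in\operatorname{Gal}(K_1/K_0)}g({}^tu)\circ g(u)
\]
descends to $K_0$ and has nonzero trace. By Lem.~\ref{lem:scalar}, it is a nonzero scalar. Since it factors through $\bigoplus_g\fh(gS)\otimes\bL^{m-1}$, the proposition follows.
\end{proof}

\subsection{Degenerations of elliptic surfaces}
Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$.

\begin{lemma}\label{lem:components}
Let $\cS$ be a flat projective model over $R$ of an elliptic surface $S/K$. Every irreducible component of $\cS_k$ is the image of an elliptic surface over $k$.
\end{lemma}

\begin{proof}
We may assume that $\cS$ is normal. A component $Z$ of $\cS_k$ then defines a discrete valuation $v$ of $K(S)$ whose residue field $k(Z)$ has transcendence degree $2$ over $k$. Let $S\to D$ be the elliptic fibration, with generic fiber $E$. Choose a finite extension $K'$ of $K(D)$ over which $E$ has semistable reduction at the places above $v|_{K(D)}$. Extend $v$ to a valuation $v'$ of $K'(E)$.

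In each of the extensions $K\subset K'\subset K'(E)$, the transcendence degree of the residue field grows by at most one. It therefore grows by exactly one each time. In particular, the residue field $\kappa$ of $v'|_{K'}$ is the function field of a curve over $k$.

Consider the center of $v'$ on the minimal regular model of $E$ over the valuation ring of $v'|_{K'}$. If the center is a component of the special fiber, the residue field of $v'$ is the function field of an elliptic or geometrically rational curve over a finite extension of $\kappa$. If the center is a closed point, then $v'$ is the valuation of an exceptional curve reached by finitely many point blowups \cite[Prop.~3]{Abh}, and the same conclusion holds. A rational curve is dominated by a constant elliptic curve. So in all cases $k(Z)$ embeds in the function field of an elliptic surface. Blowing up that surface turns the rational map to $Z$ into a morphism.
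\end{proof}

\begin{proposition}\label{prop:specialize}
Let $\cY$ be smooth and projective over $R$, and let $\pi$ be a projector on $\cY_K$ with specialization $\pi_k$. Suppose that $(\cY_{\overline K},\pi)$ is a summand of $\fh(S)\otimes\bL^r$, where $S$ is a finite disjoint union of elliptic surfaces. Then $(\cY_k,\pi_k)$ is a summand of $\fh(S')\otimes\bL^r$ for a finite disjoint union $S'$ of elliptic surfaces over $k$.
\end{proposition}

\begin{proof}
After a finite extension of $K$, we have $\pi=w\circ u$ for cycles $u$ on $\cY_K\times S$ and $w$ on $S\times\cY_K$. Let $j$ be the codimension of $w$, and write $w=\ch_j(\xi)$, where $\xi$ is a rational combination of vector bundles.

Choose a flat projective model $\cS$ of $S$, and extend these bundles to coherent sheaves on $\cS\times_R\cY$. By the flattening theorem \cite[Thm~5.2.2]{RG}, after a blowup of $\cS$ centered in the special fiber we may take the extensions to be flat over $\cS$. Since $\cY$ is smooth and $\cS\times_R\cY$ is projective over $R$, they then have finite locally free resolutions. So $\xi$ extends to a rational combination of vector bundles on $\cS\times_R\cY$.

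Specialization of cycles commutes with flat pullback, proper pushforward and Chern classes \cite[\S20.3]{Ful}. Writing $u_k$ for the specialization of $u$ to $\cY_k\times\cS_k$, we obtain
\[
\pi_k=\pr_{13*}\bigl(\ch_j(\pr_{23}^*\xi)\cap\pr_{12}^*u_k\bigr).
\]
By Lem.~\ref{lem:components}, there is a surjection $\rho\colon S'\to\cS_k$ from a finite disjoint union of elliptic surfaces. As our coefficients are rational, $u_k=(1\times\rho)_*u'$ for a cycle $u'$ on $\cY_k\times S'$ of the same dimension. Put $w'=\ch_j((\rho\times1)^*\xi)$. The projection formula gives $\pi_k=w'\circ u'$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
Let $Y$ be defined over the algebraically closed field $k$. Set $R=W(k)$ in positive characteristic and $R=k[\![t]\!]$ in characteristic zero. Lift the coefficients of the equations of $Y$ to elements of $R$ which are algebraically independent over $\bQ$. This gives a smooth projective lift $\cY$ whose generic fiber is a base change of $Y_0$. In case (b), one sees this by using one of the two linear equations to eliminate the cone coordinate. Now apply Prop.~\ref{prop:generic} and Prop.~\ref{prop:specialize}.
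\end{proof}

\section{Parshin's conjecture}\label{sec:proofs}

Let $Y$ be a variety of type (a), (b) or (c) over $\bF_q$, and set $N=\fv(Y)\otimes\bL^{1-m}$. The $\ell$-adic cohomology of $N$ is concentrated in degree $2$.

\begin{proof}[Proof of Theorem \ref{thm:Weil}]
By Thm~\ref{thm:elliptic}, after enlarging $\bF_q$ the motive $N$ is a summand of $\fh(S)$, where $S$ is a finite disjoint union of elliptic surfaces. By Thm~\ref{thm:surface} and \S\ref{sec:Weil}, each $\fh^i(S)$ is Weil of weight $i$. There are no morphisms between different weights, so $N=\bigoplus_iN_i$ with $N_i$ a summand of $\fh^i(S)$. For $i\ne2$ the motive $N_i$ has no cohomology, and is therefore zero by \S\ref{sec:Weil}. Thus $N$ is a summand of $\fh^2(S)$. It is Weil of weight $2$, and so $\fv(Y)$ is Weil of weight $2m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Parshin}]
We may enlarge $\bF_q$ and assume that $C$ is geometrically connected. The motives of $Y$ and $Y\times C$ are sums of Tate twists of
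\[
\mathbf 1,\qquad \fh^1(C),\qquad N,\qquad N\otimes\fh^1(C).
\]
These are Weil of weights $0,1,2,3$. By Lem.~\ref{lem:weights}, the two of odd weight have no motivic cohomology, and that of $\mathbf 1$ is $\HH^0(\mathbf 1,0)=\bQ$.

The same lemma gives $\HH^j(N,n)=0$ for $n\ne1$. The group $\HH^j(N,1)$ is a summand of $\HH^j(\fh(S),1)$. The latter is $\cO(S)^\times\otimes\bQ=0$ for $j=1$, is $\Pic(S)_\bQ$ for $j=2$, and is zero otherwise. Hence the motivic cohomology of $Y$ and of $Y\times C$ is concentrated in the bidegrees $(2n,n)$. This is Parshin's conjecture.

It also follows that $\CH^*(Y\times C)$ embeds, by algebraic correspondences, in a sum of copies of $\CH^0(\Spec\bF_q)$ and $\Pic(S)_\bQ$. Correspondences preserve numerical triviality, and a numerically trivial line bundle on $S$ is torsion because the ground field is finite. So a numerically trivial class in $\CH^*(Y\times C)$ is zero.
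\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Write $K=\bF_q(C)$ and $\fh(C)=\mathbf 1\oplus\fh^1(C)\oplus\bL$. The restriction $\CH^*(Y\times C)\to\CH^*(Y_K)$ is surjective. The summand $\fh(Y)\otimes\fh^1(C)$ has only odd weights, so its Chow groups vanish. Classes from $\fh(Y)\otimes\bL$ are supported over closed points of $C$, so they restrict to zero. Hence the injective map $\CH^*(Y)\to\CH^*(Y_K)$ is also surjective. Homologically trivial classes then vanish by Thm~\ref{thm:Parshin}.

For the last assertion, use the localization sequence
\[
K_i(Y\times C)\to K_i(Y_K)\to\bigoplus_{v\in C}K_{i-1}(Y_{\bF_q(v)}),
\]
where $v$ runs over the closed points. For $i\ge2$, both outer terms are torsion by Thm~\ref{thm:Parshin}.
\end{proof}

\end{document}
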